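# Independent sets in graphs of given degree and clique number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph with average degree at most $d$ and clique number at most $r$ has an independent set of size $\Omega\big(\frac nd\cdot\frac{\log d}{\log r}\big)$, with an absolute implied constant. We also show that this is best possible for all $2\le r\le d$. This settles a problem of Bansal, Gupta and Guruganesh. It determines the order of the constant in the Ajtai–Erdős–Komlós–Szemerédi conjecture, improving the best known dependence on $r$ from $1/r$ to $1/\log r$. We obtain corresponding bounds for the number of independent sets, the fractional chromatic number and the Lovász theta function.

## 1. Introduction

Write $\alpha(G)$, $\omega(G)$ and $i(G)$ for the independence number, the clique number and the number of independent sets of a graph $G$. Logarithms are natural. How small can $\alpha(G)$ be if $G$ has $n$ vertices, average degree $d$ and $\omega(G)\le r$?

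### Previous results

For $r=2$, Ajtai, Komlós and Szemerédi [2] proved $\alpha=\Omega(n\log d/d)$, and Shearer [13] obtained the constant $1-o(1)$. Ajtai, Erdős, Komlós and Szemerédi [1] conjectured that $\alpha\ge c_r\,n\log d/d$ for every fixed $r$. Shearer [14] proved this up to a factor $\log\log d$, and OpenAI [12] proved the conjecture in 2026. Kang [11] refined that proof to give $c_r=\Omega(1/r)$. Davies, Dhawan, Methuku, Nguyen and Seo [8] extended Kang's bound to fractional colourings with local demands.

These bounds give nothing beyond Turán's theorem once $r\ge\log d$. In that range the best bound is due to Bansal, Gupta and Guruganesh [4]. Together, the known results give
$$
\alpha(G)=\Omega\left(\frac nd\,\max\left\{\frac{\log d}{r},\ \sqrt{\frac{\log d}{\log r}}\right\}\right).
$$

The authors of [4] proposed that the truth is $\frac nd\cdot\frac{\log d}{\log r}$. They gave a matching construction for $r\ge\log d$ and posed the problem of closing the gap. Alon [3] had proved the proposed bound under the stronger hypothesis that all neighbourhoods are $(r-1)$-colourable.

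### New results

Throughout, $r\ge2$ is an integer.

**Theorem 1.** *Let $d\ge2$, and let $G$ have $n$ vertices, average degree at most $d$, and $\omega(G)\le r$. Then*
$$
\alpha(G)\ge10^{-5}\,\frac nd\cdot\frac{\log d}{\log r}
\qquad\text{and}\qquad
\log i(G)\ge10^{-5}\,\frac nd\cdot\frac{\log^2d}{\log r}.
$$

**Theorem 2.** *For all integers $2\le r\le d$ there are graphs $G$, with arbitrarily large order $n$, that have maximum degree at most $d$, have $\omega(G)\le r$, and satisfy*
$$
\alpha(G)\le\frac{2n}{d}\left\lceil\frac{2\log 2d}{\log r}\right\rceil\le10\,\frac nd\cdot\frac{\log d}{\log r},
\qquad
\log i(G)=O\left(\frac nd\cdot\frac{\log^2d}{\log r}\right).
$$

Thus the optimal $c_r$ is $\Theta(1/\log r)$. For fixed $r$ and $d\to\infty$, Theorem 2 gives the constant $4/\log r+o(1)$. So Shearer's constant $1-o(1)$, which extends to graphs excluding any fixed tripartite graph [9], fails for $K_{56}$-free graphs.

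Theorem 1 follows from an inequality with no degree assumption. For $\lambda\in[0,\infty)^{V(G)}$ put
$$
Z_G(\lambda)=\sum_{I\text{ independent}}\ \prod_{v\in I}\big(e^{\lambda_v}-1\big).
$$

**Theorem 3.** *If $\omega(G)\le r$, then for all positive vectors $\lambda$ and $w$,*
$$
\log Z_G(\lambda)\ \ge\ \sum_v w_v\log\frac{e\lambda_v}{w_v}\ -\ 5000\log r\sum_{uv\in E(G)}w_uw_v .
$$

**Corollary 4.** *Let $G$ have maximum degree at most $\Delta$, where $\Delta\ge3$.*

*(a) If $\omega(G)\le r$, then the fractional chromatic number satisfies $\chi_f(G)=O(\Delta\log r/\log\Delta)$.*

*(b) The Lovász theta function satisfies $\vartheta(G)/\alpha(G)=O\big(\Delta(\log\log\Delta/\log\Delta)^2\big)$.*

Part (a) improves the bounds $O(r\Delta/\log\Delta)$ of [8] and $O(\Delta\sqrt{\log r/\log\Delta})$ of [5]. It is tight for $r\le\Delta$ by Theorem 2. Part (b) improves the exponent $3/2$ of [4] to $2$. It was observed in [4] that the bound of Theorem 1 would have this consequence. We do not obtain the analogue of (a) for the ordinary chromatic number.

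### Method

Our final step, from $i$ to $\alpha$, uses the sampling argument of Cooper, Dutta and Mubayi [6]. For a hereditary class, they sample vertices at random and estimate in two ways the expected number of independent sets that survive. This turns a known bound on $\alpha$ into a bound on $i$.

The function $Z_G$ is that same expectation for a large blow-up of $G$: replace each vertex by $k$ nonadjacent twins, keep each twin of $v$ with probability $\lambda_v/k$, and let $k\to\infty$. Our deduction goes in the opposite direction to that of [6]. We bound the expectation directly, by induction over a hereditary class, and then deduce the bound on $\alpha$.

The induction uses the "entropy minus energy" potential of [12], which was adapted from Davies [7]. From [12] we also take the idea of bounding triangles at a global maximizer, using sparse subsets and the entropy of walks in neighbourhoods. Lemmas 5(a) and 8 are versions of those steps, and we prove them in full. Used alone, they lose a polynomial in $r$.

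The main new step is Lemma 7, which is available because we count. It replaces a dense set of edges by soft penalties, at a cost per edge that is logarithmic in $r$ and in the inverse density. Lemma 5(b) finds such a set, of density $r^{-O(1)}$, whenever triangles obstruct the induction. The polynomial losses therefore end up inside a logarithm.

**Notation.** For a vector $w$ and a set $A$, let $w(A)=\sum_{x\in A}w_x$, and let $w_A$ be the vector equal to $w$ on $A$ and to $0$ elsewhere. The *mass* of an edge or triangle is the product of its vertex weights. The mass of a family is the sum of the masses of its members. We write $N(x)$ for the open neighbourhood of $x$, and we set $0\log0=0$.

## 2. A triangle lemma

Let $H$ be a graph with positive vertex weights $u$, and let $C\ge1$. Call $(H,u)$ *$C$-thin* if, for every $R\ge2$ and every vertex set $B$ with $u(B)\le R$,
$$
u\big(\{y:\ u(N(y)\cap B)>C\log R\}\big)\le R^{-2}.
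$$

**Lemma 5.** *Let $(H,u)$ be $C$-thin, with total edge mass $M$. Let $\mathcal T$ be a family of triangles of $H$, of mass $T$.*

*(a) We have $T\le(2000C)^2M$.*

*(b) Let $0<\delta\le1$ and $S=(2000C/\delta^2)^2$. Suppose that $T>\delta M$, and that some edges are marked so that each triangle of $\mathcal T$ has at least two marked edges. Then there are sets $A,B$ with $u(A),u(B)\le S^6$ and*
$$
\sum_{a\in A,\ b\in B,\ ab\text{ marked}}u_au_b\ge\delta^2/3 .
$$

**Proof.** Put $c(a,b)=\sum_{z:\,abz\in\mathcal T}u_z$. Suppose $T>\theta M$ for some $\theta>0$. Repeatedly choose an edge with $0<c(a,b)\le\theta$, discard the triangles containing it, and update $c$. Each edge is chosen at most once and costs mass at most $\theta u_au_b$. So a nonempty family remains, in which every positive value of $c$ exceeds $\theta$.

For (b), do this with $\theta=\delta$. For (a), suppose the bound fails, and do it with $\delta=1$ and $\theta=S=(2000C)^2$. In both cases, call the remaining family $\mathcal T$. All positive values of $c$ now exceed $\delta$.

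Choose an ordered triangle $(Y,X_0,X_1)$ of $\mathcal T$ with probability proportional to its mass. For $i=1,2$, given the previous choices, let $X_{i+1}=z$ with probability $u_z/c(Y,X_i)$, among those $z$ with $YX_iz\in\mathcal T$. Given $Y$, the sequence $(X_i)$ is a stationary Markov chain. Each $(Y,X_i,X_{i+1})$ has the same symmetric law, so all five variables have the same marginal.

For $X$ one of these variables and $W$ a tuple of them, define
$$
h(X\mid W)=\mathbb E\log\frac{u_X}{\Pr(X\mid W)} .
$$
This is the conditional Shannon entropy plus the constant $\mathbb E\log u_Y$. Put
$$
f_1=h(X_1\mid Y,X_0)=\mathbb E\log c(Y,X_0),\qquad f_2=h(X_2\mid Y,X_0),\qquad g=f_2-\log\delta .
$$
Then $f_2\ge h(X_2\mid Y,X_0,X_1)=f_1\ge\log\delta$. We claim that
$$
g\le\log S. \tag{1}
$$

*An entropy bound for $X_3$.* The probability that $(Y,X_0,X_1,X_2)=(y,a,b,z)$ is proportional to $u_yu_au_bu_z/c(y,b)$, on the tuples with $yba,ybz\in\mathcal T$. This is symmetric in $y$ and $b$. Hence $h(X_2\mid X_0,X_1)=f_2$, and by stationarity $h(X_3\mid X_1,X_2)=f_2$.

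From now on let $W=(X_0,X_1)$. The chain rule and the Markov property give
$$
h(X_2\mid Y,W,X_3)=h(X_2\mid Y,W)+h(X_3\mid Y,W,X_2)-h(X_3\mid Y,W)=2f_1-f_2 .
$$
Since conditioning does not increase entropy,
$$
\begin{aligned}
h(X_3\mid W)&=h(X_2\mid W)+h(X_3\mid W,X_2)-h(X_2\mid W,X_3)\\
&\le 2f_2-(2f_1-f_2)\ \le\ 3g+\log\delta .
\end{aligned}\tag{2}
$$

*Using thinness.* Condition on $W$. Both $\Pr(Y=z\mid W)$ and $\Pr(X_3=z\mid W)$ are at most $u_z/\delta$. For each possible value $z$ of $X_3$, define the positive integer
$$
k(z)=1+\left\lfloor\log\frac{u_z}{\delta\Pr(X_3=z\mid W)}\right\rfloor ,
$$
and let $B_j=\{z:k(z)=j\}$. These objects depend on $W$. We have $u(B_j)\le\delta e^j$, and (2) gives $\mathbb E\,k(X_3)\le1+3g$.

Apply thinness to $B_j$ with $R=e^j/\delta$. Since $\log R\le j/\delta$,
$$
\mathbb E\big[u(N(Y)\cap B_j)\mid W\big]\le C\log R+u(B_j)\frac{R^{-2}}{\delta}\le\frac{2Cj}{\delta}.
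$$
Now $X_3\in N(Y)$ and $h(X_3\mid Y,W)=f_2$. By Jensen's inequality,
$$
\begin{aligned}
f_2-3\,\mathbb E\log k(X_3)&\le\log\mathbb E\,\frac{u_{X_3}\,k(X_3)^{-3}}{\Pr(X_3\mid Y,W)}\\
&\le\log\sum_{j\ge1}j^{-3}\,\mathbb E\,u(N(Y)\cap B_j)\ \le\ \log\frac{4C}{\delta}.
\end{aligned}
$$
A second use of Jensen's inequality gives $g\le\log(4C/\delta^2)+3\log(1+3g)$. As $3\log(1+3g)\le g/2+6$ for $g\ge0$, and $4e^6<2000$, claim (1) follows.

In case (a) we have $f_1>\log\theta=\log S\ge g=f_2$, contradicting $f_1\le f_2$.

In case (b), the random variables
$$
\log\frac{c(Y,X_0)}{\delta}\qquad\text{and}\qquad\log\frac{u_{X_2}}{\delta\Pr(X_2\mid Y,X_0)}
$$
are nonnegative and have means at most $\log S$. Each exceeds $6\log S$ with probability at most $1/6$. The edge $X_1X_2$ is marked with probability at least $2/3$. So, with probability at least $1/3$, this edge is marked and both variables are at most $6\log S$.

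Fix a value $(y,a_0)$ of $(Y,X_0)$ for which this event has conditional probability at least $1/3$. Put
$$
A=\{a:\ ya_0a\in\mathcal T\},\qquad B=\{b:\ u_b\le\delta S^6\Pr(X_2=b\mid y,a_0)\}.
$$
Both sets have weight at most $\delta S^6$. On the event just described, $X_1\in A$ and $X_2\in B$. Since $\Pr(X_1=a,X_2=b\mid y,a_0)\le u_au_b/\delta^2$, the result follows. ∎

## 3. Layered systems and softening

Fix
$$
t=4\cdot10^8r^2,\qquad\beta=151\log t .
$$
A *system* consists of the following data:

- a finite graph $H$ whose vertex set $\Omega$ is partitioned into possibly empty *layers* $\Omega_1,\dots,\Omega_t$, each inducing a graph of clique number at most $r$;
- a symmetric matrix $U\in[0,\infty)^{\Omega\times\Omega}$ with $U(x,y)=0$ whenever $x,y$ lie in the same layer, including when $x=y$.

An edge is *inner* if it lies in one layer, and *cross* otherwise. A *configuration* is a vector $m\in\mathbb Z_{\ge0}^\Omega$ whose support is independent in $H$. For $\lambda\in[0,\infty)^\Omega$, define
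$$
Z(\lambda)=\sum_{m\text{ configuration}}e^{-\langle m,Um\rangle/2}\prod_x\frac{\lambda_x^{m_x}}{m_x!}.
$$
This series is dominated by the series for $e^{\lambda(\Omega)}$, which justifies the termwise limits and derivatives below.

Let $K$ be the symmetric matrix obtained from $U$ by adding $t$ at each inner edge and $\beta$ at each cross edge. For $w\ge0$ supported within the support of $\lambda$, put
$$
F(\lambda,w)=\sum_xw_x\log\frac{e\lambda_x}{w_x}-\frac12\langle w,Kw\rangle,\qquad\Phi(\lambda)=\max_wF(\lambda,w).
$$
The maximum exists because $F\to-\infty$ as $w(\Omega)\to\infty$.

**Proposition 6.** *In every system, $\log Z(\lambda)\ge\Phi(\lambda)$ for all $\lambda$.*

We prove this by induction on the number of cross edges, which are removed as follows. Let $A$ and $B$ be subsets of two different layers, and let $s\ge0$. To *soften* $(A,B)$ at level $s$:

1. For all $x\in A$ and $y\in B$, increase $U(x,y)$ and $U(y,x)$ by $re^{-s}+s\mathbf 1_{xy\in E(H)}$.
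2. Delete all edges between $A$ and $B$.
3. Multiply $\lambda_x$ by $\exp(-re^{-s}/2)$ for each $x\in A\cup B$.

The result is again a system, with a new vector $\lambda$. Write $U_s$ for its matrix and $Z_s$ for its value of $Z$.

**Lemma 7.** *For every $s\ge0$ we have $Z_s\le Z(\lambda)$.*

**Proof.** For a configuration $m$ of the softened system, put $a=m(A)$ and $b=m(B)$. Let $\ell=\sum m_xm_y$, summed over the deleted edges $xy$. Steps 1 and 3 multiply the term of $m$ by
$$
\exp\Big(-s\ell-re^{-s}\big(ab+\tfrac{a+b}2\big)\Big).
$$
Hence $Z_s\to Z(\lambda)$ as $s\to\infty$. Choose $m$ at random, with probability proportional to its term in $Z_s$. Then
$$
\frac{d}{ds}\log Z_s=-\mathbb E\,\ell+re^{-s}\,\mathbb E\big[ab+\tfrac{a+b}2\big]. \tag{3}
$$
It suffices to show that (3) is nonnegative.

For the rest of the proof, adjacency and $\lambda$ refer to the softened system. Define
$$
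\rho_x=\lambda_x\,e^{-(U_sm)_x}\,\mathbf 1_{m(N(x))=0}.
$$
Let $x,y$ be nonadjacent, possibly equal, and let $\varphi$ be a nonnegative function. Comparing the terms of $m$ and $m+\mathbf e_x+\mathbf e_y$, where $\mathbf e_x$ is a unit vector, gives
$$
e^{-U_s(x,y)}\,\mathbb E[\rho_x\rho_y\,\varphi(m)]=\mathbb E\big[m_x(m_y-\mathbf 1_{x=y})\,\varphi(m-\mathbf e_x-\mathbf e_y)\big]. \tag{4}
$$
Terms with zero coefficient on the right are omitted. Take $\varphi=1$ and sum over the deleted edges, on which $U_s\ge s$. This gives
$$
\mathbb E\,\ell\le e^{-s}\,\mathbb E[\rho(A)\rho(B)]. \tag{5}
$$

The set $A$ has clique number at most $r$. By the weighted Turán theorem of Motzkin and Straus, the sum of $\rho_x\rho_y$ over ordered nonadjacent pairs in $A$, including equal pairs, is at least $\rho(A)^2/r$. On these pairs $U_s=0$, and the sum of $m_x(m_y-\mathbf 1_{x=y})$ over them is $a(a-1)$. Summing (4) with $\varphi=(b+1)/(a+1)$ therefore gives
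$$
\mathbb E\Big[\rho(A)^2\,\frac{b+1}{a+1}\Big]\le r\,\mathbb E\big[a(b+1)\mathbf 1_{a\ge2}\big]\le r\,\mathbb E[a(b+1)].
$$
The same holds with $A$ and $B$ exchanged. By the AM–GM inequality,
$$
\mathbb E[\rho(A)\rho(B)]\le\frac12\,\mathbb E\Big[\rho(A)^2\frac{b+1}{a+1}+\rho(B)^2\frac{a+1}{b+1}\Big]\le r\,\mathbb E\big[ab+\tfrac{a+b}2\big].
$$
Together with (5), this shows that (3) is nonnegative. ∎

## 4. Maximizers of the potential

Let $w$ maximize $F(\lambda,\cdot)$. If $\lambda_x>0$, the derivative in $w_x$ at $0$ is $+\infty$, so $w_x>0$. Stationarity gives
$$
w_x=\lambda_xe^{-(Kw)_x}. \tag{6}
$$
In particular, we may restrict the maximization to $w_x=\lambda_xp_x$ with $p\in[0,1]^\Omega$. As $F$ is jointly continuous in $(\lambda,p)$, the function $\Phi$ is continuous.

For the rest of this section assume that all $\lambda_x$ are positive. Put $\psi(q)=q\log q-q+1$. Substituting (6) into $F$ shows that, for every $w'\ge0$,
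$$
0\le F(\lambda,w)-F(\lambda,w')=\sum_xw_x\,\psi\Big(\frac{w'_x}{w_x}\Big)+\frac12\big\langle w'-w,\,K(w'-w)\big\rangle. \tag{7}
$$

**Lemma 8.** *With the weights $u=tw$, each layer is $5r$-thin, and $H$ is $5rt^3$-thin.*

**Proof.** Put $\tilde K=K/t$. Within a layer, $\tilde K$ is the adjacency matrix. Multiplying (7) by $t$ shows that its right side remains nonnegative with $u,\tilde K$ in place of $w,K$.

Let $R\ge2$, and let $B$ lie in one layer with $u(B)\le R$. We claim that, for each $i$, the set
$$
A=\{y\in\Omega_i:\ (\tilde Ku_B)_y>5r\log R\}
$$
has weight less than $R^{-2}$.

Suppose not. Start with $A'=A$. While some $y\in A'$ has $u(N(y)\cap A')>R^{-2}u(A')$, replace $A'$ by $N(y)\cap A'$. The chosen vertices, together with any vertex of the current set, form a clique. So there are at most $r-1$ steps. At the end $u(A')\ge R^{-2r}$, and $\nu=u_{A'}/u(A')$ satisfies $\langle\nu,\tilde K\nu\rangle\le R^{-2}$.

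Apply (7) to $u'=u-u_B+R^2\nu$. We have $\psi\le1$ on $[0,1]$, $\psi(1)=0$, and $\psi(1+z)\le z\log(1+z)$ for $z\ge0$. So the sum involving $\psi$ is at most $R+R^2\log(1+R^{2r+2})$. The quadratic term is
$$
\tfrac12\langle u_B,\tilde Ku_B\rangle+\tfrac12R^4\langle\nu,\tilde K\nu\rangle-R^2\langle\nu,\tilde Ku_B\rangle\le R^2-5rR^2\log R .
$$
Dividing by $R^2$ gives $5r\log R\le\frac32+(2r+3)\log R$. This is false for $r,R\ge2$, which proves the claim. Taking $B\subseteq\Omega_i$ shows that each layer is $5r$-thin.

Now let $B\subseteq\Omega$ be arbitrary with $u(B)\le R$, and put $B_j=B\cap\Omega_j$. Apply the claim to each pair $(\Omega_i,B_j)$, with $tR$ in place of $R$. The $t^2$ exceptional sets have total weight at most $R^{-2}$. Since $\tilde K\ge1/t$ on edges, every other vertex $y$ satisfies
$$
u(N(y)\cap B)\le t\sum_j(\tilde Ku_{B_j})_y\le5rt^2\log(tR)\le5rt^3\log R.\qquad∎
$$

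Measure the following masses with the weights $w$. Let $M_0$ and $M_1$ be the masses of the inner and cross edges. Let $T_0$ be the mass of the triangles lying in one layer, and $T_1$ the mass of those meeting exactly two layers. For a set $X$, put $Q(X)=\frac12\langle w_X,Kw_X\rangle$.

**Lemma 9.** $\displaystyle\sum_xw_x\,Q(N(x))\le2\log(2t)\,(M_0+M_1)+6tT_0+2t^2T_1.$

**Proof.** Fix $x$, and write $N=N(x)$ and $N_j=N\cap\Omega_j$. Put $p_j=1/2$ for the layer containing $x$, and $p_j=1/(2t-2)$ for every other layer. Choose $J$ with law $p$, and set
$$
w'=w-w_N+w_{N_J}/p_J.
$$
Then $\mathbb E\,w'=w$. Taking expectations in (7) gives
$$
0\le\sum_jw(N_j)\log\frac1{p_j}+\sum_j\frac{Q(N_j)}{p_j}-Q(N).
$$
Here $Q(N_j)$ is $t$ times the edge mass of $N_j$. Multiply by $w_x$ and sum over $x$.

The first sum contributes at most $2\log(2t)(M_0+M_1)$. In the second, a triangle lying in one layer is counted three times, with coefficient $2t$. A triangle meeting exactly two layers is counted once, with coefficient at most $2t^2$. ∎

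## 5. Proof of Proposition 6

Suppose the proposition fails, and take a failing system with the fewest cross edges. The function $D=\log Z-\Phi$ is continuous, $D(0)=0$, and $D(\lambda^0)<0$ for some $\lambda^0$.

Choose $\eta>0$ with $D(\lambda^0)+\eta\lambda^0(\Omega)<0$. Let $\lambda$ minimize $D(\lambda)+\eta\lambda(\Omega)$ over $0\le\lambda\le\lambda^0$. Then $\lambda\ne0$, $D(\lambda)<0$, and
$$
D(\lambda')\ge D(\lambda)+\eta\big(\lambda(\Omega)-\lambda'(\Omega)\big)\qquad\text{for }0\le\lambda'\le\lambda. \tag{8}
$$
Delete the vertices with $\lambda_x=0$, which preserves all these properties. Let $w$ maximize $F(\lambda,\cdot)$, and use the notation of Section 4.

**Step 1: cross edges are sparse.** Let $A,B$ lie in different layers, and let $e(A,B)$ be the mass of the edges between them. We claim that
$$
e(A,B)\le re^{1-\beta}\,(1+w(A))(1+w(B)). \tag{9}
$$
We may assume there is such an edge. Soften $(A,B)$ at level $s=\beta-1$. The new system has fewer cross edges, so the proposition holds for it. Evaluating its potential at $w$ and using Lemma 7, we get
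$$
\log Z(\lambda)\ge\log Z_s\ge\Phi(\lambda)+e(A,B)-re^{1-\beta}\Big(w(A)w(B)+\frac{w(A)+w(B)}2\Big).
$$
Since $D(\lambda)<0$, this proves (9).

**Step 2: there are few triangles.** We claim that
$$
tT_0\le\frac t4M_0\qquad\text{and}\qquad t^2T_1\le M_0+M_1. \tag{10}
$$
Passing from $w$ to $u=tw$ multiplies edge masses by $t^2$ and triangle masses by $t^3$. The first inequality follows from Lemmas 8 and 5(a), applied in each layer, because $(2000\cdot5r)^2=t/4$.

Suppose the second fails. Apply Lemma 5(b) to $(H,u)$ and the triangles meeting exactly two layers. Mark the cross edges, and take $C=5rt^3$ and $\delta=1/t$. Then $S=(10^4rt^5)^2\le t^{12}$. We obtain sets $A,B$ with $w(A),w(B)\le t^{72}$ and
$$
\sum_{i\ne j}e(A\cap\Omega_i,\,B\cap\Omega_j)\ge\frac1{3t^4}.
$$
By (9), the left side is at most $t^2\cdot re^{1-\beta}\cdot4t^{144}=4er/t^5$. This is a contradiction, since $t>12er$.

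**Step 3: adding one vertex.** Fix $x\in\Omega$. Let $\lambda'$ be obtained by multiplying $\lambda_x$ by $e^{-\varepsilon}$. Then $\Phi(\lambda')\ge F(\lambda',w)=\Phi(\lambda)-\varepsilon w_x$, so (8) gives
$$
\log Z(\lambda')-\log Z(\lambda)\ge-\varepsilon w_x+\eta\lambda_x(1-e^{-\varepsilon}).
$$
Divide by $\varepsilon$, let $\varepsilon\downarrow0$, and use (6). This yields
$$
\frac{\partial\log Z}{\partial\lambda_x}\le\frac{w_x}{\lambda_x}-\eta<e^{-(Kw)_x}.
$$
Termwise differentiation shows that $\partial Z/\partial\lambda_x=Z(\lambda^x)$, where
$$
\lambda^x_y=\lambda_y\,e^{-U(x,y)}\,\mathbf 1_{y\notin N(x)}.
$$
Since $\lambda^x\le\lambda$, another use of (8) gives
$$
\Phi(\lambda^x)-\Phi(\lambda)\le\log Z(\lambda^x)-\log Z(\lambda)<-(Kw)_x .
$$
On the other hand, by (7) and $\psi(0)=1$,
$$
\Phi(\lambda^x)\ge F\big(\lambda^x,\,w-w_{N(x)}\big)\ge\Phi(\lambda)-w(N(x))-Q(N(x))-(Uw)_x .
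$$
Hence, for every $x$,
$$
\big((K-U)w\big)_x<w(N(x))+Q(N(x)).
$$
Multiply by $w_x/2$ and sum over $x$. Lemma 9 and (10) give
$$
\begin{aligned}
tM_0+\beta M_1&<(1+\log2t)(M_0+M_1)+3tT_0+t^2T_1\\
&\le(2+\log2t)(M_0+M_1)+\tfrac34tM_0 .
\end{aligned}
$$
This is impossible, because both $t/4$ and $\beta$ exceed $2+\log2t$. ∎

## 6. The lower bounds and their consequences

**Proof of Theorem 3.** Take the system with layers $V(G)\times\{i\}$ and $U=0$, in which $(u,i)$ and $(v,j)$ are adjacent exactly when $uv\in E(G)$. Assign to $(v,i)$ the values $\lambda_v/t$ and $w_v/t$. Grouping configurations by the projection of their support to $V(G)$ shows that $Z=Z_G(\lambda)$.

The first term of $F$ equals $\sum_vw_v\log(e\lambda_v/w_v)$. Each edge $uv$ of $G$ gives $t$ inner edges and $t(t-1)$ cross edges. It therefore contributes at most $(1+\beta)w_uw_v$ to the quadratic term. Finally,
$$
1+\beta\le2992+302\log r\le5000\log r,
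$$
so Proposition 6 gives the result. ∎

**Proof of Theorem 1.** Put $\kappa=5000\log r$. Take $\lambda_v=\log2$ for all $v$, so that $Z_G(\lambda)=i(G)$. Take $w_v=z$ for all $v$, where $z=\log d/(\kappa d)$. Since $\log d\le2d^{1/4}$, we have $e\lambda_v/z\ge d^{3/4}$. Theorem 3 gives
$$
\log i(G)\ge\frac34nz\log d-\frac{\kappa nd}{2}z^2=\frac{n\log^2d}{4\kappa d}.
$$

Now sample as in [6], keeping each vertex with probability $1/d$. The expected number of surviving independent sets is at least $i(G)\,d^{-\alpha(G)}$. It is at most the expected number of surviving subsets, which is $(1+1/d)^n$. Thus
$$
\log i(G)\le\alpha(G)\log d+n/d. \tag{11}
$$
If $\log d\ge8\kappa$, the last two displays give $\alpha(G)\ge n\log d/(8\kappa d)$. Otherwise Turán's theorem gives $\alpha(G)\ge n/(2d)\ge n\log d/(16\kappa d)$. ∎

**Proof of Corollary 4(a).** Let $c$ be any nonnegative integer weighting of $V=V(G)$. By linear programming duality, it suffices to find an independent set of weight $\Omega\big(c(V)\log\Delta/(\Delta\log r)\big)$. Discard the vertices of weight $0$.

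For each $v$, split $[0,1)$ into $c_v$ equal half-open intervals, and create one copy of $v$ for each interval. Join copies of $u$ and $v$ when $uv\in E(G)$ and their intervals intersect. The resulting graph $G'$ has $c(V)$ vertices and clique number at most $r$. Each edge $uv$ produces at most $c_u+c_v$ edges, so $G'$ has average degree at most $2\Delta$.

Let $I'$ be a maximum independent set of $G'$. For $\tau\in[0,1)$, let $I_\tau$ consist of the vertices $v$ whose copy containing $\tau$ lies in $I'$. Each $I_\tau$ is independent in $G$, and $\int_0^1c(I_\tau)\,d\tau=|I'|$. So some $I_\tau$ has weight at least $\alpha(G')$, and Theorem 1 applied to $G'$ completes the proof. ∎

**Proof of Corollary 4(b).** We follow [4]. The number $\vartheta(G)$ is the maximum of $\sum_vx_v$, where $x_v=\|\mathbf z_v\|^2=\mathbf z_v\cdot\mathbf z_0$, the vector $\mathbf z_0$ is a unit vector, and adjacent vertices have orthogonal vectors. In any feasible solution, the $x_v$ sum to at most $1$ on each clique.

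We use Halperin's rounding theorem [10], in the form stated in [4, §2]: for any feasible solution and $0\le\eta\le1/2$,
$$
\alpha(G)=\Omega\left(\frac{\Delta^{2\eta}}{\Delta\sqrt{\log\Delta}}\,\big|\{v:x_v\ge\eta\}\big|\right).
$$
We may assume that $\Delta$ is large. Put $L=\log\Delta$, $\eta=2\log L/L$ and $\alpha=\alpha(G)$, and split $\sum_vx_v$ into three parts.

- Vertices with $x_v<L^{-2}$ contribute at most $n/L^2\le(\Delta+1)\alpha/L^2$.
- Vertices with $L^{-2}\le x_v<\eta$ induce a graph of clique number at most $L^2$. By Theorem 1 there are $O(\alpha\Delta\log L/L)$ of them, so they contribute $O\big(\alpha\Delta(\log L/L)^2\big)$.
- Vertices with $x_v\ge\eta$ contribute $O(\alpha\Delta L^{-7/2})$, by Halperin's theorem.

Adding the three parts proves the bound. ∎

## 7. The construction

**Proof of Theorem 2.** Put
$$
k=\left\lceil\frac{2\log2d}{\log r}\right\rceil,\qquad q=\lfloor d/k\rfloor+1.
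$$
Then $3\le k\le5\log d/\log r$ and $d/k<q\le d$.

The vertex set is $[q]^k$, so $n=q^k$. For each axis-parallel line and each point on it, choose a colour from $[r]$ uniformly and independently. Thus each point has $k$ colours, one for each line through it. Join two points if they lie on a common line and have different colours on that line.

The maximum degree is at most $k(q-1)\le d$. Two neighbours of a point that lie on different lines through it differ in two coordinates, so they are nonadjacent. The neighbours on any one line are properly coloured with $r-1$ colours. Hence every neighbourhood is $(r-1)$-colourable, and $\omega(G)\le r$.

We claim that some outcome has $\alpha(G)<2n/q$. This is trivial if $q=1$. Otherwise put $m=2n/q$, and fix a set $I$ of $m$ points. A line containing $j\ge1$ points of $I$ spans no edge of $I$ with probability $r^{-(j-1)}$. Each direction has $m/2$ lines, so in each direction the numbers $j-1$ sum to at least $m/2$. Therefore
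$$
\Pr(I\text{ is independent})\le r^{-km/2}\le(2d)^{-m}.
$$
There are $\binom nm\le(eq/2)^m<(2d)^m$ choices of $I$, which proves the claim.

For this outcome, $\alpha(G)<2n/q<2nk/d$. The bound on $i(G)$ follows from (11), which holds for every graph. Disjoint unions give arbitrarily large examples. ∎

Since its neighbourhoods are $(r-1)$-colourable, this construction also shows that Alon's bound [3] is tight for all $2\le r\le d$.

## References

1. M. Ajtai, P. Erdős, J. Komlós and E. Szemerédi, On Turán's theorem for sparse graphs, *Combinatorica* 1 (1981), 313–317.
2. M. Ajtai, J. Komlós and E. Szemerédi, A note on Ramsey numbers, *J. Combin. Theory Ser. A* 29 (1980), 354–360.
3. N. Alon, Independence numbers of locally sparse graphs and a Ramsey type problem, *Random Structures Algorithms* 9 (1996), 271–278.
4. N. Bansal, A. Gupta and G. Guruganesh, On the Lovász theta function for independent sets in sparse graphs, STOC 2015; arXiv:1504.04767.
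5. M. Bonamy, T. Kelly, P. Nelson and L. Postle, Bounding χ by a fraction of Δ for graphs without large cliques, arXiv:1803.01051.
6. J. Cooper, K. Dutta and D. Mubayi, Counting independent sets in hypergraphs, arXiv:1310.6672.
7. E. Davies, Random independent sets and local sparsity, arXiv:2609.04654.
8. E. Davies, A. Dhawan, A. Methuku, H. Nguyen and J. Seo, Fractional colorings of $K_r$-free graphs with local demands, arXiv:2611.04297.
9. A. Dhawan, O. Janzer and A. Methuku, Independent sets and colorings of $K_{t,t,t}$-free graphs, arXiv:2511.17191.
10. E. Halperin, Improved approximation algorithms for the vertex cover problem in graphs and hypergraphs, *SIAM J. Comput.* 31 (2002), 1608–1623.
11. Kang, 2026; result as reported in [8, §1.1].
12. OpenAI, A logarithmic independence bound for clique-free graphs, 2026.
13. J. B. Shearer, A note on the independence number of triangle-free graphs, *Discrete Math.* 46 (1983), 83–87.
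14. J. B. Shearer, On the independence number of sparse graphs, *Random Structures Algorithms* 7 (1995), 269–271.
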